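\documentclass[a4paper, 11pt]{article}
\usepackage[a4paper,hmargin={2.54cm,2.54cm},vmargin={3.17cm,3.17cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\detm}{\operatorname{det}_2}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\jb}[1]{\langle #1\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{statement}{Statement}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\large \textbf{Global existence and scattering for the Novikov--Veselov equation at energies not exceeding the ground state}
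\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\textbf{Abstract.} We prove that the Novikov--Veselov equation, on the plane and on every flat torus, has global solutions for Sobolev data of arbitrary size, provided that the energy does not exceed the bottom of the spectrum of the associated Schr\"odinger operator. On the plane and strictly below the spectrum this holds in $H^s$ for all $s>-1$. In that case the solutions remain bounded in $H^s$ and, under a mild decay assumption, scatter to linear waves.

\section{Introduction}
This paper is devoted to the Cauchy problem for the Novikov--Veselov equation
\begin{subequations}\label{NV}
\begin{align}
&\partial_t v=4\Re\big(4\partial_z^3v+\partial_z(vw)-E\partial_zw\big),\\
&\partial_{\bar z}w=-3\partial_zv,\qquad v=\bar v,\qquad E\in\R,\\
&v(x,0)=v_0(x).
\end{align}
\end{subequations}
Here $z=x_1+ix_2$, and $x$ runs over $\R^2$ or over a torus $\mathbb T=\R^2/\Gamma$. We also regard frequencies $\eta$ as complex numbers, and fix $w$ by $\hat w=-3(\bar\eta/\eta)\hat v$; on the torus $w$ has zero mean. The linear part of (\ref{NV}) generates the group $U(t)$ with symbol $e^{it\omega}$, where
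\[
\omega(\eta)=-(\eta^3+\bar\eta^3)\big(1-3E|\eta|^{-2}\big).
\]

Equation (\ref{NV}) goes back to Manakov \cite{M} and to Veselov and Novikov \cite{VN}. It plays the role of KdV for the two-dimensional operator $L=-\Delta+v$ at the single energy level $E$. Namely, it is equivalent to the operator identity
\begin{equation}\label{triple}
\begin{gathered}
\partial_tv=(A+B)(L-E)-(L-E)A,\qquad A=A_0+A_1,\\
A_0=8(\partial_z^3+\partial_{\bar z}^3),\qquad A_1=2(w\partial_z+\bar w\partial_{\bar z}),\qquad B=\Omega v:=4\Re\partial_zw.
\end{gathered}
\end{equation}
Note that $\Omega$ is the skew-adjoint Fourier multiplier with symbol $-3i(\eta^3+\bar\eta^3)/|\eta|^2$.

We study initial data that satisfy the spectral condition
\begin{equation}\label{cond}
E\leqslant E_0(v_0),\qquad\text{where } E_0(v)=\inf\operatorname{spec}(-\Delta+v).
\end{equation}
On the plane $E_0\leqslant0$, so there (\ref{cond}) concerns zero and negative energies. We ask whether the solutions exist for all time, and whether solitons or other coherent structures can appear in them.

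On the plane the local theory is well developed. Well-posedness in $H^s(\R^2)$ was proved for $s>1/2$ in \cite{An} ($E=0$) and \cite{KM} ($E<0$), for $s>-3/4$ and $E=0$ in \cite{AG}, and for all $E$ in the whole subcritical range $s>-1$ in the recent preprint \cite{CCR}. The classical conservation laws have no sign, and at $E=0$ some smooth solutions blow up \cite{TT}. At zero energy, global solutions under condition (\ref{cond}) were obtained in \cite{P,MP}, and by Nachman, Perry and Tataru \cite{NPT} for $v_0\in\dot H^{-1}+L^1$. At negative energy, inverse scattering \cite{GN,N} gives global solutions for regular, well localized data whose scattering data are assumed to be nonsingular, and Kazeykina \cite{K1} proved that such solutions decay uniformly. Sufficiently localized traveling waves were excluded in \cite{KN,K2} at negative energy and in \cite{K3} at zero energy; the last paper was our starting point. On the torus there are the finite-gap solutions of \cite{VN} and a local theory for mean zero data at $E=0$ \cite{AG}. We know of no earlier global result in $H^s$, even for small data, either at negative energy or on the torus.

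Our main results are the following two theorems. The notion of solution is that of the local theory recalled in Subsection \ref{local}.

\begin{theorem}\label{global}
In each of the following cases problem (\ref{NV}) with real $v_0$ has a global solution $v\in C(\R;H^s)$.
\begin{enumerate}
\item $v_0\in H^s(\R^2)$, $s>-1$, and $E<E_0(v_0)$. In this case $E<E_0(v(t))$ for all $t$, and $\sup_t\|v(t)\|_{H^s}<\infty$.
\item $v_0\in H^s(\R^2)$, $s>1$, and $E\leqslant E_0(v_0)$. In this case
\begin{equation}\label{linfty}
\sup_t\|v(t)\|_{L^\infty}\leqslant C_s\big(1+|E|+\|v_0\|_{H^s}^2\big).
\end{equation}
\item $v_0\in H^s(\mathbb T)$, $s>2$, and $E\leqslant E_0(v_0)$, the lattice $\Gamma$ being arbitrary. In this case $\sup_t\|v(t)\|_{H^s}<\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{scat}
In case 1 of Theorem \ref{global} suppose also that $\hat v_0\in L^p_{\rm loc}$ for some $p>4$. (This holds if $v_0\in L^q$ with $1\leqslant q<4/3$, for instance if $|v_0|\leqslant C(1+|x|)^{-3/2-\varepsilon}$.) Then there is $v_*\in H^s(\R^2)$ such that
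\[
\|v(t)-U(t)v_*\|_{H^s}\to0\qquad\text{as }t\to\pm\infty.
\]
\end{theorem}

Thus the large time asymptotics of these solutions contains no solitons and no breathers. Case 1 covers all nonnegative data and all small data at any $E<0$, and any given $v_0\in H^s$ once $-E$ is large. Case 2 includes $E=0$, where it allows data such as $(1+|x|^2)^{-3/4}$, which lie outside $\dot H^{-1}+L^1$. At $E=0$ condition (\ref{cond}) cannot be relaxed to $E\leqslant E_0(v_0)+\varepsilon$, as one sees by applying the scaling $v\mapsto c^2v(cx,c^3t)$, $c\to0$, to the examples of \cite{TT}. We do not claim that (\ref{cond}) is necessary for an individual solution to be global.

The proof starts from the modified Fredholm determinant of the Faddeev integral equation, whose $\bar\partial$-equation is the tool used against solitons in \cite{KN,K2,K3}. We show that below the ground state its logarithm gives a \emph{coercive} conservation law, which controls a norm stronger than the critical one by a logarithm. This gain suffices to make the high frequencies perturbative. Determinants have served a similar purpose in one dimension \cite{KVZ} and for isospectral surfaces \cite{OPS}. Estimate (\ref{linfty}) comes from a function of the spectral parameter with values in the unit disk; a related positivity property appears in \cite{AP}. On the torus the scattering data are replaced by the sizes of the real ovals of the Fermi curve. This curve was studied in \cite{Kr,FKT,IKN}, and we treat its ovals as the gaps of Hill's operator are treated in \cite{Po}.

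The plan of the paper is as follows. Section \ref{direct} sets up the scattering theory at negative energy. Theorems \ref{global} and \ref{scat} are derived in Sections \ref{secglobal} and \ref{secscat} from a number of lemmas, which are proved in Section \ref{seclemmas}. The local theory and the proofs of two essentially known statements are given in the Appendix.

\section{Direct scattering for the two-dimensional Schr\"odinger equation at negative energy}\label{direct}
Let $E=-m^2$, $m>0$. We write $\hat f(\eta)=\int e^{-ix\cdot\eta}f\,dx$ and $\jb\eta=(1+|\eta|^2)^{1/2}$. The operator norm is denoted by $\|\cdot\|$ and the Schatten classes by $\fS_p$. For $N\geqslant3$ let $\mathcal C_N$ be the space of continuous functions with $\sup\jb\eta^N|f(\eta)|<\infty$. Let $\cZ$ be the class of real $v$ such that $\hat v\in\mathcal C_N$ for all $N$.

Put $\Lambda=\{|\lambda|\geqslant m\}$ and $T=\{|\lambda|=m\}$. For $\lambda\in\Lambda$ let
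\[
e_\lambda=e^{\frac i2(\lambda z-m^2\bar z/\lambda)},\quad P_\lambda(\eta)=|\eta|^2+\lambda\eta-\frac{m^2\bar\eta}{\lambda},\quad \xi=\frac{m^2}{\lambda}-\bar\lambda,\quad \ell=|\lambda|+\frac{m^2}{|\lambda|}.
\]
Then $(-\Delta-E)(e_\lambda f)=e_\lambda P_\lambda(-i\nabla)f$ and $\bar e_\lambda=e^{ix\cdot\xi}e_\lambda$. On $T$ we have $\xi=0$ and $e_\lambda>0$. The map $\lambda\mapsto\xi$ is a diffeomorphism of $\Lambda\setminus T$ onto $\C\setminus0$ with Jacobian $|\xi|\ell/|\lambda|^2$, and we freely regard functions of $\lambda$ as functions of $\xi$. After a rotation of the $\eta$-plane, $P_\lambda=|\eta|^2+|\xi|\eta_1+i\ell\eta_2$. Hence
\begin{equation}\label{P}
P_\lambda(\xi-\eta)=\overline{P_\lambda(\eta)},\quad |P_\lambda(\eta)|\geqslant|\eta||\eta-\xi|,\quad \operatorname{meas}\{|P_\lambda|\leqslant\tau\}\leqslant C\min(\tau,\tau^{3/2}/\ell).
\end{equation}
Since $P_\lambda$ is smooth and vanishes at $0$ and $\xi$,
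\begin{equation}\label{vanish}
\text{if $F$ is continuous and $F/P_\lambda\in L^2_{\rm loc}$, then $F(0)=F(\xi)=0$.}
\end{equation}

For $v\in\cZ$ let $Vf=(2\pi)^{-2}\hat v*f$. We write the Faddeev equation and the Faddeev functions in the form
\begin{equation}\label{H}
H=\hat v-V(H/P_\lambda),\qquad \mu(x,\lambda)=1-\frac1{(2\pi)^2}\int e^{ix\cdot\eta}\frac{H(\eta)}{P_\lambda(\eta)}\,d\eta,\qquad\psi=e_\lambda\mu.
\end{equation}
Then $H=\widehat{v\mu}$ and $L\psi=E\psi$. The scattering data are
\[
a(\lambda)=H(0),\qquad b(\lambda)=H(\xi),\qquad r(\lambda)=\frac{b(\lambda)}{4\pi\bar\lambda}.
\]
We also introduce two operators on $L^2$, both linear in $v$, and a modified Fredholm determinant:
\[
K_\lambda=\frac{|P_\lambda|^{1/2}}{P_\lambda}\,V\,|P_\lambda|^{-1/2},\qquad K^0=(m^2-\Delta)^{-1/2}v(m^2-\Delta)^{-1/2},\qquad D(\lambda)=\detm(I+K_\lambda).
\]
The function $y=|P_\lambda|^{1/2}H/P_\lambda$ solves $(I+K_\lambda)y=y_0$, where $y_0=|P_\lambda|^{1/2}\hat v/P_\lambda$. Consequently
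\begin{equation}\label{bform}
b-\hat v(\xi)=-\frac1{(2\pi)^2}\int y_1\,(I+K_\lambda)^{-1}y_0\,d\eta,\qquad y_1=\frac{\hat v(\xi-\cdot)}{|P_\lambda|^{1/2}},\qquad\|y_1\|_{L^2}=\|y_0\|_{L^2}.
\end{equation}

\begin{statement}\label{classic}
Let $v\in\cZ$. Then:
\begin{enumerate}
\item $D$ is real, continuous on $\Lambda$, and tends to $1$ at infinity. On $T$ it equals $\detm(I+K^0)$.
\item Where $D\neq0$, equation (\ref{H}) is uniquely solvable in each $\mathcal C_N$. The solution is continuous in $\lambda$ and tends to $\hat v$ in $\mathcal C_N$ as $\lambda\to\infty$. The function $\mu-1$ and its $x$-derivatives tend to $0$ as $x\to\infty$ and as $\lambda\to\infty$. On $T$ the function $\mu$ is real.
\item Where $|\lambda|>m$ and $D\ne0$, in the sense of distributions,
\begin{equation}\label{dbar}
\partial_{\bar\lambda}\mu=re^{ix\cdot\xi}\bar\mu,\qquad\partial_{\bar\lambda}a=\frac{|b|^2}{4\pi\bar\lambda},\qquad\partial_\lambda\ln|D|=\frac{\hat v(0)-a}{4\pi\lambda}.
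\end{equation}
\end{enumerate}
\end{statement}
Up to normalization these facts are classical \cite{GN,HN,N,KN}. They are derived in Subsection \ref{appclassic}.

For $\rho>0$ define the norms
\[
\cN_\rho(v)^2=\int\frac{\ln(2+|\eta|/\rho)}{\rho^2+|\eta|^2}\,|\hat v(\eta)|^2d\eta.
\]
They decrease in $\rho$, are equivalent to each other, and are weaker than the $H^s$ norm for any $s>-1$. As $\jb\cdot^{-2}*\jb\cdot^{-2}\asymp\jb\eta^{-2}\ln(2+|\eta|)$, we have $\|K^0\|_{\fS_2}\asymp\cN_m(v)$. So for $v\in H^s$ the operator $L$ is defined by its quadratic form, and $E<E_0(v)$ means that the eigenvalues $\nu_k$ of $K^0$ exceed $-1$. For such $v$ put
\[
\beta(v)=-\ln\detm(I+K^0)=\sum_k\big(\nu_k-\ln(1+\nu_k)\big).
\]
Since $\nu-\ln(1+\nu)\geqslant\nu^2/(2+2|\nu|)$, we have $\|K^0\|_{\fS_2}^2\leqslant2\beta(1+\|K^0\|_{\fS_2})$. Also $\ln(1+\nu_k)\geqslant\nu_k-\beta$. Therefore
\begin{equation}\label{coercive}
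\|K^0\|_{\fS_2}\leqslant1+2\beta,\qquad I+K^0\geqslant e^{-1-\beta}.
\end{equation}

Let $\Av_\rho$ denote the mean value over the circle $|\lambda|=\rho$, and let
\[
W_\rho(\xi)=\frac{\ln_+(|\lambda|/\rho)}{8\pi^3|\xi|\ell}.
\]

\begin{statement}\label{trace}
Let $v\in\cZ$ and $E<E_0(v)$. Then $D\geqslant e^{-\beta(v)}$ on $\Lambda$, so that the scattering data are nonsingular. For $\rho\geqslant m$,
\begin{equation}\label{traceform}
\hat v(0)-\Av_\rho a=4\int_{|\lambda|>\rho}|r|^2d^2\lambda,\qquad-\Av_\rho\ln D=\int W_\rho|b|^2d\xi.
\end{equation}
In particular $\beta(v)=\int W_m|b|^2d\xi$.
\end{statement}

\begin{proof}
Consider the set of $\tau\in[0,1]$ for which the determinant of the potential $\tau v$ has no zeros in $\Lambda$. It is open and contains $0$. For $\tau$ in this set, (\ref{dbar}) gives $\partial_{\bar\lambda}\partial_\lambda(-\ln D)=|r|^2\geqslant0$. The subharmonic function $-\ln D$ vanishes at infinity and equals $\beta(\tau v)\in[0,\beta(v)]$ on $T$. Hence $D\geqslant e^{-\beta(v)}$, so the set is also closed and contains $1$.

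The first formula in (\ref{traceform}) is Green's formula for $\partial_{\bar\lambda}(a/\lambda)=4\pi|r|^2$. With (\ref{dbar}) it gives $\rho\frac d{d\rho}\Av_\rho\ln D=\frac2\pi\int_{|\lambda|>\rho}|r|^2d^2\lambda$. It remains to integrate in $\rho$ and to use $16\pi^2|r|^2d^2\lambda=|b|^2d\xi/(|\xi|\ell)$.
\end{proof}

Finally, we need a form of the similarity principle for generalized analytic functions \cite{V}, which were brought into this problem in \cite{GN}. Its proof is in Subsection \ref{appvekua}.

\begin{statement}\label{vekua}
Let $v$ be as in Statement \ref{trace} and fix $x$. Let $F$ be continuous on $\Lambda$ and real on $T$, with $F=O(|\lambda|^n)$ and $\partial_{\bar\lambda}F=re^{ix\cdot\xi}\bar F$. Put $f=re^{ix\cdot\xi}\bar F/F$ (and $f=0$ where $F=0$),
\begin{equation}\label{phi}
\Phi(\lambda)=\frac1\pi\int_\Lambda\frac{f(\zeta)}{\lambda-\zeta}\,d^2\zeta,\qquad\varphi(\lambda)=\Phi(\lambda)+\overline{\Phi(m^2/\bar\lambda)}.
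\end{equation}
Then $F=e^\varphi\sum_{|k|\leqslant n}\gamma_k\lambda^k$, and the sum is real on $T$. In particular, for $F=\mu(x,\cdot)$ we get $\mu=e^{\varphi-\varphi(\infty)}$ with $e^{\varphi(\infty)}$ real, and $\mu>0$ on $T$.
\end{statement}

\section{Proof of Theorem \ref{global}}\label{secglobal}
We first state five lemmas; their proofs are postponed to Section \ref{seclemmas}. The first three concern the plane.

\begin{lemma}\label{dyn}
Let $v(t)$ be the smooth solution of (\ref{NV}) with $v_0\in\cZ$ and $E<E_0(v_0)$. On its whole interval of existence $E<E_0(v(t))$, the quantities $\beta$ and $a(\lambda)$ are constant, and $b(\lambda,t)=e^{it\omega(\xi)}b(\lambda,0)$.
\end{lemma}

\begin{lemma}\label{high}
There is an absolute constant $\delta_0>0$ with the following property. Let $s>-1$, $v\in\cZ$, $E<E_0(v)$, $R\geqslant2+2m$ and $\cN_R(v)\leqslant\delta_0$. Then the weight $\mathcal W=\int_R^\infty\rho^{2s+1}W_\rho\,d\rho$ satisfies
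\[
c_s|\xi|^{2s}1_{|\xi|>2R}\leqslant\mathcal W\leqslant C_s|\xi|^{2s}1_{|\xi|>R/2},\qquad\Big|\int\mathcal W\big(|b|^2-|\hat v|^2\big)d\xi\Big|\leqslant C_s\cN_R(v)\|v\|_{H^s}^2.
\]
The constants depend only on $s$.
\end{lemma}

\begin{lemma}\label{point}
Let $v\in\cZ$, $E<E_0(v)$ and $R>m$. Then for all $x$
\[
|v(x)-E|\leqslant\Big(R+\frac1\pi\int_{|\lambda|>R}|r|\,d^2\lambda\Big)^2+R^2+\frac1\pi\int_{|\lambda|>R}|\lambda||r|\,d^2\lambda.
\]
\end{lemma}

On the torus, $\hat v(\eta)$, $\eta\in\Gamma^*$, are the Fourier coefficients. By scaling we may assume that the nonzero vectors of the dual lattice $\Gamma^*$ have length at least $1$. The equation and condition (\ref{cond}) involve only $v-E$, and the mean of $v$ is conserved, so we may assume $\hat v(0)=0$. Then $E_0\leqslant0$, and $E=-m^2$ with $m\geqslant0$. In the periodic case all constants may depend on $\Gamma$ and $m$. For $\zeta\in\C^2$ put
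\[
L_\zeta=e^{-i\zeta\cdot x}(L-E)e^{i\zeta\cdot x}=P^\zeta(-i\nabla)+v,\qquad P^\zeta(\eta)=(\eta+\zeta)\cdot(\eta+\zeta)+m^2.
\]
For $\xi\in\Gamma^*\setminus0$ choose $p_\xi\in\R^2$ orthogonal to $\xi$ with $|p_\xi|^2=m^2+|\xi|^2/4$. Let
\[
O_\xi=\{p\in\R^2\colon|p-p_\xi|\leqslant\tfrac1{12},\ \ker L_{-\xi/2+ip}\ne0\},\qquad Z_\rho(v)^2=\sum_{\eta\neq0}\ln\Big(1+\sqrt{|\eta|/\rho}\Big)\frac{|\hat v(\eta)|^2}{|\eta|^2}.
\]

\begin{lemma}\label{perdet}
Let $v(t)$ be a smooth periodic solution, $\zeta\in\C^2$, and let $c\in\C$ be such that $P^\zeta+c\neq0$ on $\Gamma^*$. Then $\detm\big(I+(P^\zeta(-i\nabla)+c)^{-1}(v-c)\big)$ does not depend on $t$. In particular the sets $O_\xi$ do not depend on $t$.
\end{lemma}

\begin{lemma}\label{perhigh}
There are $\delta_1,R_1>0$ with the following property. If $v$ is smooth, real and periodic with zero mean, $R\geqslant R_1$ and $Z_R(v)\leqslant\delta_1$, then there are numbers $b_\xi$, $|\xi|\geqslant R$, such that for all $s\geqslant0$
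\[
\tfrac12|b_\xi|\leqslant|\xi|\operatorname{diam}O_\xi\leqslant8|b_\xi|,\qquad\sum_{|\xi|\geqslant R}|\xi|^{2s}|b_\xi-\hat v(\xi)|^2\leqslant C_sZ_R(v)^2\|v\|_{H^s}^2.
\]
\end{lemma}

\textbf{A continuity argument.} Let $v(t)$, $t\in J\ni0$, be as in Lemma \ref{dyn}, and let $s>-1$. We claim that
\begin{equation}\label{claim}
\text{if $m$, $\|v_0\|_{H^s}$, $\sup_J\cN_1(v(t))\leqslant M$, then $\sup_J\|v(t)\|_{H^s}\leqslant C(s,M)$.}
\end{equation}
For $R\geqslant2+2m$ the bound on $\cN_1$ gives
\begin{equation}\label{low}
\int_{|\eta|\leqslant2R}\jb\eta^{2s}|\hat v(t)|^2\leqslant\frac{CR^{2s+2}}{\ln R},\qquad\cN_R(v(t))^2\leqslant\frac C{\ln R}+\frac{C\|v(t)\|_{H^s}^2}{R^{2s+2}},
\end{equation}
with $C=C(s,M)$. Suppose that $\cN_R(v_0)$ and $\cN_R(v(t))$ are at most $\delta\leqslant\delta_0$. Since $|b|$ is conserved, Lemma \ref{high} at times $0$ and $t$ yields
\begin{equation}\label{star}
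\int_{|\eta|>2R}\jb\eta^{2s}\big(|\hat v(t)|^2+|b|^2\big)\leqslant C_s\int_{|\eta|>R/2}\jb\eta^{2s}|\hat v_0|^2+C_s\delta\big(\|v_0\|_{H^s}^2+\|v(t)\|_{H^s}^2\big).
\end{equation}
Add the first inequality of (\ref{low}), and fix $\delta=\delta(s)$ so small that the last term is absorbed. We get $\|v(t)\|_{H^s}^2\leqslant CR^{2s+2}/\ln R$, and then $\cN_R(v(t))^2\leqslant C'/\ln R$ by (\ref{low}). At $t=0$ the last bound follows from (\ref{low}) alone. Choose $R$ with $C'/\ln R\leqslant\delta^2/4$. By continuity $\cN_R(v(t))\leqslant\delta/2$ throughout $J$, and (\ref{claim}) follows.

\medskip
\textbf{Case 1.} For $v_0\in\cZ$, Lemma \ref{dyn} and (\ref{coercive}) bound $\cN_1(v(t))$ in terms of $m$ and $\beta(v_0)$. By (\ref{claim}) all Sobolev norms stay bounded, so the solution is global.

For general $v_0$ take $v_0^j\in\cZ$ converging to $v_0$ in $H^s$. Then $K^0(v_0^j)\to K^0(v_0)$ in $\fS_2$. So, after dropping finitely many $j$, we have $E<E_0(v_0^j)$ and $\beta(v_0^j)\to\beta(v_0)$. The solutions $v^j(t)$ are therefore bounded in $H^s$ uniformly in $j$ and $t$. By Subsection \ref{local}, $v$ is global and $v^j(t)\to v(t)$ in $H^s$. The bounds, including (\ref{coercive}), pass to the limit.

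For later use we note a consequence of (\ref{low}) and (\ref{star}). If $b^j$ is the scattering function of $v_0^j$, then
\begin{equation}\label{tails}
\lim_{R\to\infty}\ \sup_{j,t}\int_{|\eta|>R}\jb\eta^{2s}\big(|\hat v^j(t)|^2+|b^j|^2\big)=0.
\end{equation}

\medskip
\textbf{Case 2.} Suppose first that $v_0\in\cZ$ and $E<E_0(v_0)$. Since $\cN_R(v_0)\leqslant C\|v_0\|_{L^2}/R$, Lemma \ref{high} applies to $v_0$ with $R=C(1+m+\|v_0\|_{L^2})$. It gives $\int_{|\xi|>2R}|\xi|^{2s}|b|^2\leqslant C_s\|v_0\|_{H^s}^2$. As $s>1$, it follows that $\int_{|\lambda|>3R}|\lambda||r|\leqslant C_s\|v_0\|_{H^s}$. This integral is conserved, so Lemma \ref{point} gives (\ref{linfty}). Denote the right side of (\ref{linfty}) by $M_0$; we may assume $C_s\geqslant1$.

We now need Sobolev bounds that do not involve $\beta(v_0)$. Put $\kappa^2=2M_0$, and let $\tilde K$ and $\tilde\beta$ be $K^0$ and $\beta$ with $m$ replaced by $\kappa$. Along the solution $\|\tilde K\|\leqslant1/2$, so $\tilde\beta\asymp\|\tilde K\|_{\fS_2}^2$. The right side of (\ref{NV}) is the right side at energy $-\kappa^2$ minus $(E+\kappa^2)\Omega v$. By Lemma \ref{dyn} the first part does not change $\tilde\beta$. Hence
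\[
\frac{d\tilde\beta}{dt}=-(E+\kappa^2)\Tr\Big[\big(\tilde K-\tilde K^2(I+\tilde K)^{-1}\big)\tilde K(\Omega v)\Big].
\]
Here $\Tr\tilde K(v)\tilde K(\Omega v)=0$, because the symbol of $\Omega$ is odd. Moreover,
\[
\|\Omega(fg)\|_{L^1}\leqslant C\|f\|_{H^1}\|g\|_{H^1}.
\]
Indeed, $\Omega$ maps $W^{1,3/2}$ to $L^{3/2}$ and has kernel $O(|x|^{-3})$. So $\|\Omega F\|_{L^1}\leqslant C\|F\|_{W^{1,3/2}}$ for $F$ supported in a unit disk, and one sums over a partition of unity. By duality $\|\tilde K(\Omega v)\|\leqslant C\|v\|_{L^\infty}$, and so $|d\tilde\beta/dt|\leqslant CM_0^2\tilde\beta$. By Gronwall's inequality and (\ref{claim}),
\begin{equation}\label{growth}
\sup_{|t|\leqslant t_1}\|v(t)\|_{H^\sigma}\leqslant C\big(\sigma,t_1,M_0,\|v_0\|_{H^\sigma}\big),\qquad\sigma\geqslant0.
\end{equation}

Next let $v_0\in H^\infty$ and $E\leqslant E_0(v_0)$. Take $v_0^j\in\cZ$ converging to $v_0$ in $H^\infty$, and put $E_j=E-\|v_0^j-v_0\|_{L^\infty}-1/j<E_0(v_0^j)$. The solutions $v^j$ at energies $E_j$ satisfy (\ref{linfty}) and (\ref{growth}). By (\ref{diff}) they converge to $v$ in $L^2$ on its interval of existence. So $v$ obeys the same bounds and is global.

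Finally, approximate $v_0\in H^s$ by its convolutions with nonnegative mollifiers. This preserves (\ref{cond}), because $E_0$ is concave and translation invariant. We conclude by (\ref{growth}) with $\sigma=s$ and Subsection \ref{local}.

\medskip
\textbf{Case 3.} Let $v_0$ be smooth and fix a real $\zeta\notin\Gamma^*$, so that $P^\zeta\asymp\jb\eta^2$ on $\Gamma^*$. If $\psi_0>0$ is the periodic ground state of $L$ at $t=0$, then for $f\ne0$
\[
(L_\zeta f,f)=\int_{\mathbb T}\psi_0^2\,\big|\nabla(e^{i\zeta\cdot x}f/\psi_0)\big|^2+(E_0-E)\|f\|_{L^2}^2>0.
\]
Define $K^0$ and $\beta$ as before, with $P^\zeta(-i\nabla)$ in place of $m^2-\Delta$. By Lemma \ref{perdet} with $c=0$, the determinant $\detm(I+K^0)>0$ is conserved. Hence $I+K^0$ stays positive, and (\ref{coercive}) gives
\[
\sum_\eta\jb\eta^{-2}\ln(2+|\eta|)\,|\hat v(\eta,t)|^2\leqslant C(1+\beta(v_0))^2.
\]
So (\ref{low}) holds with sums in place of integrals and $Z_R$ in place of $\cN_R$. If $Z_R(v_0)$ and $Z_R(v(t))$ are at most $\delta\leqslant\delta_1$, Lemmas \ref{perdet} and \ref{perhigh} give $|b_\xi(t)|\leqslant16|b_\xi(0)|$, whence
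\[
\sum_{|\xi|\geqslant R}|\xi|^{2s}|\hat v(\xi,t)|^2\leqslant C\|v_0\|_{H^s}^2+C\delta^2\|v(t)\|_{H^s}^2.
\]
With this in place of (\ref{star}), the continuity argument bounds $\|v(t)\|_{H^s}$ in terms of $\|v_0\|_{H^s}$ and $\beta(v_0)$. General $v_0$ are handled by mollification, since $\beta$ is finite and continuous at $v_0$. Theorem \ref{global} is proved.

\section{Proof of Theorem \ref{scat}}\label{secscat}
By scaling let $m=1$; we may also take $p<\infty$. Truncating and mollifying $\hat v_0$, we choose the data $v_0^j\in\cZ$ of Case 1 so that in addition $\hat v_0^j\to\hat v_0$ in $L^p_{\rm loc}$. Let $b^j$, $r^j$ be their scattering data, and put
\[
\|f\|_X^2=\|f\|_{H^s}^2+\int_{|\eta|<1}|\eta|^{-1}|\hat f|^2d\eta.
\]
The next three lemmas are also proved in Section \ref{seclemmas}.

\begin{lemma}\label{lowlemma}
$\sup_{j,t}\|v^j(t)\|_X<\infty$ and $\sup_j\int_\Lambda|\lambda|^{2s+2}|r^j|^2d^2\lambda<\infty$.
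\end{lemma}

\begin{lemma}\label{conv}
There is a function $b$ such that $\int\jb\xi^{2s}|b^j-b|^2d\xi\to0$.
\end{lemma}

\begin{lemma}\label{disp}
Let $|t_n|\to\infty$, $j_n\to\infty$ and $u_n=v^{j_n}(t_n)$. Then:
\begin{enumerate}
\item $\|\chi*u_n\|_{L^\infty}\to0$ for every Schwartz function $\chi$;
\item $\hat u_n-e^{it_n\omega}b^{j_n}\to0$ in measure on compact subsets of $\C\setminus0$.
\end{enumerate}
\end{lemma}

Define $v_*$ by $\hat v_*=b$. Given $|t_n|\to\infty$, choose $j_n\geqslant n$ so that $u_n=v^{j_n}(t_n)$ satisfies $\|u_n-v(t_n)\|_{H^s}\leqslant1/n$. We have
\[
\|K^0(u_n)\|\leqslant\|\chi*u_n\|_{L^\infty}+C\cN_1(u_n-\chi*u_n).
\]
The last term is uniformly small if $0\leqslant\hat\chi\leqslant1$ and $\hat\chi=1$ on a large disk. Thus $\|K^0(u_n)\|\to0$, while the $\fS_2$ norms are bounded. Therefore
\[
\int W_1|b^{j_n}|^2=\beta(u_n)=\tfrac12\|K^0(u_n)\|_{\fS_2}^2+o(1)=\int W_1|\hat u_n|^2+o(1),
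\]
where the last equality is (\ref{tau2}) below with $\rho=m$. The weight $W_1\asymp\jb\xi^{-2}\ln(2+|\xi|)$ is at most $C\jb\xi^{2s}$. So by Lemmas \ref{conv} and \ref{disp} the functions $e^{-it_n\omega}\hat u_n$ converge to $b$ locally in measure, and their norms in $L^2(W_1d\xi)$ converge to that of $b$. Hence they converge in $L^2(W_1d\xi)$, and by (\ref{tails}) also in $L^2(\jb\xi^{2s}d\xi)$. This means that $U(-t_n)v(t_n)\to v_*$ in $H^s$. Theorem \ref{scat} is proved.

\section{Proofs of Lemmas \ref{dyn}--\ref{perhigh} and \ref{lowlemma}--\ref{disp}}\label{seclemmas}

\begin{proof}[Proof of Lemma \ref{dyn}]
The evolution law is classical; we verify it in our class. Let $J\ni0$ be the maximal interval on which $E<E_0(v(t))$. It is open. On $J$, by Statement \ref{trace} and Subsections \ref{local}, \ref{appclassic}, $H$ exists for every $\lambda\in\Lambda$ and is a $C^1$ function of $t$ with values in $\mathcal C_N$.

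Define $\sigma(\eta)$ by $A_0(e^{ix\cdot\eta}e_\lambda)=\sigma(\eta)e^{ix\cdot\eta}e_\lambda$. Then $\sigma(0)=-i\lambda^3+im^6\lambda^{-3}$ and $\sigma(\xi)=\overline{\sigma(0)}$, so that
\[
\sigma(\xi)-\sigma(0)=i(\lambda^3+\bar\lambda^3)(1-m^6|\lambda|^{-6})=i\omega(\xi).
\]
Put $f=e_\lambda^{-1}(\partial_t-A+\sigma(0))\psi$. By (\ref{triple}), $(L-E)(e_\lambda f)=0$, that is, $P_\lambda\hat f=-V\hat f$. By (\ref{H}), $\jb\eta^N\hat f\in L^1$ for all $N$. So $V\hat f\in\mathcal C_N$ solves the homogeneous equation (\ref{H}), and $f=0$.

Now apply $\Delta+E$ to $\partial_t\psi=(A-\sigma(0))\psi$, divide by $e_\lambda$ and take the Fourier transform:
\[
\partial_tH-(\sigma(\eta)-\sigma(0))H=-P_\lambda\hat F,\qquad F=e_\lambda^{-1}A_1\psi\in L^2.
\]
By (\ref{vanish}) the left side vanishes at $0$ and at $\xi$. This gives the evolution of $a$ and $b$ on $J$. By Statement \ref{trace}, $\beta$ is constant on $J$. Then (\ref{coercive}) shows that $J$ is also closed in the interval of existence.
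\end{proof}

\begin{proof}[Proof of Lemma \ref{high}]
For $|\lambda|\geqslant2m$ we have $\frac34|\lambda|\leqslant|\xi|\leqslant|\lambda|\leqslant\ell\leqslant\frac54|\lambda|$, which gives the bounds on $\mathcal W$. We claim that
\begin{equation}\label{S3}
\|K_\lambda(f)\|_{\fS_3}\leqslant C_0\,\cN_\rho(f),\qquad|\lambda|=\rho\geqslant2m.
\end{equation}
By (\ref{P}) and scaling it suffices to estimate $h(-i\nabla)fh(-i\nabla)$, where $h=(|\eta||\eta-\xi|)^{-1/2}$ and $|\xi|=1$. Suppose first that $\hat f$ is supported in $|\eta|\leqslant4$. Since $h\in L^{4,\infty}$, Cwikel's theorem \cite{Cw} bounds $|f|^{1/2}h(-i\nabla)$ in the weak class $\fS_{4,\infty}\subset\fS_6$ by $C\|f\|_{L^2}^{1/2}$, and (\ref{S3}) follows. If $\hat f$ is supported in $|\eta|\geqslant4$, then even the $\fS_2$ norm obeys (\ref{S3}), because there $\int h^2(\eta')h^2(\eta'+\eta)d\eta'\leqslant C|\eta|^{-2}\ln|\eta|$.

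Let $\delta_0=1/(2C_0)$ and $\tau_n(f_1,\dots,f_n)=\Av_\rho\Tr K_\lambda(f_1)\cdots K_\lambda(f_n)$. By (\ref{traceform}), for $\rho\geqslant R$,
\begin{equation}\label{series}
\int W_\rho|b|^2d\xi=\sum_{n\geqslant2}\frac{(-1)^n}n\,\tau_n(v,\dots,v).
\end{equation}
The same identity holds for every $\rho\geqslant m$ and every potential $\varepsilon f$ with $f\in\cZ$ and $\varepsilon$ small. For such potentials the Neumann series for $H$ converges in $\mathcal C_N$ uniformly in $\lambda$, by (\ref{opbounds}). Comparing the terms of order $\varepsilon^2$ gives
\begin{equation}\label{tau2}
\tfrac12\tau_2(f,f)=\int W_\rho|\hat f|^2d\xi.
\end{equation}
Now let $\rho\geqslant R$, and let $\hat f$ be supported in $|\eta|\leqslant\rho/(2n)$. The first $n$ terms of the Neumann series are supported in $|\eta|\leqslant\rho/2$. So $b=O(\varepsilon^{n+1}\jb\xi^{-N})$ for $|\lambda|\geqslant\rho$, and therefore $\tau_n(f,\dots,f)=0$.

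For $n\geqslant3$ write $v=v_1+v_2$, where $\hat v_1$ is $\hat v$ times a continuous radial cutoff with values in $[0,1]$, equal to $1$ for $|\eta|\leqslant\rho/(4n)$ and to $0$ for $|\eta|\geqslant\rho/(2n)$. As $\tau_n(v_1,\dots,v_1)=0$, the number $\tau_n(v,\dots,v)$ is a sum of $n$ terms $\tau_n(v_1,\dots,v_1,v_2,v,\dots,v)$. In a trace the frequencies add up to zero. Hence such a term vanishes if all arguments other than $v_2$ are truncated to $|\eta|\leqslant\rho/(4n^2)$. Telescoping once more and using (\ref{S3}), we obtain
\[
|\tau_n(v,\dots,v)|\leqslant n^2C_0^n\,\cN_R(v)^{n-2}\int_{|\eta|\geqslant\rho/(4n^2)}\frac{\ln(2+|\eta|/\rho)}{|\eta|^2}\,|\hat v|^2d\eta.
\]
The integral of the last factor against $\rho^{2s+1}d\rho$ over $\rho\geqslant R$ is at most
\[
C_sn^{4s+4}\int_{|\eta|\geqslant1/(4n^2)}|\eta|^{2s}|\hat v|^2d\eta\leqslant C_sn^{4s+8}\|v\|_{H^s}^2.
\]
Since $C_0\cN_R(v)\leqslant1/2$, summation over $n\geqslant3$ in (\ref{series}) completes the proof.
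\end{proof}

\begin{proof}[Proof of Lemma \ref{point}]
By Statement \ref{vekua}, $\psi(\cdot,m)>0$. Put
\[
u=\partial_z\ln\psi(\cdot,m),\qquad\psi_1=\partial_z\psi-u\psi,\qquad\psi_2=\partial_{\bar z}\psi-\bar u\psi,
\]
and fix $x$. By (\ref{dbar}), $\partial_{\bar\lambda}\psi=r\bar\psi$. Hence $\partial_{\bar\lambda}\psi_1=r\bar\psi_2$ and $\partial_{\bar\lambda}\psi_2=r\bar\psi_1$.

For $\theta\in\C$ with $|\theta|=1$, the function $F=(\theta\psi_1+\bar\theta\psi_2)/e_\lambda$ satisfies the hypotheses of Statement \ref{vekua} with $n=1$, and $F\sim i\theta\lambda/2$ at infinity. So its zeros are roots of a polynomial $\gamma_1\lambda^2+\gamma_0\lambda+m^2\bar\gamma_1$ with $\gamma_1\neq0$. One root is $\lambda=m$, and the product of the roots has modulus $m^2$. Thus $F\ne0$ for $|\lambda|>m$. As $\theta$ is arbitrary, $|\psi_1|\ne|\psi_2|$ for $|\lambda|>m$. Since $S=\psi_2/\psi_1\to0$ at infinity, we conclude that
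\[
|S|<1,\qquad|\partial_{\bar\lambda}S|=|r|(1-|S|^2)\leqslant|r|\qquad\text{for }|\lambda|>m.
\]

The equation for $\mu$ reads $2i\lambda\partial_{\bar z}\mu=v\mu-\Delta\mu+2im^2\lambda^{-1}\partial_z\mu$, and its right side tends to $v$ as $\lambda\to\infty$. Therefore
\[
\frac{\psi_1}\psi=\frac{i\lambda}2-u+o(1),\qquad\frac{\psi_2}\psi=-\bar u+\frac{v-E+o(1)}{2i\lambda},\qquad S=\frac{S_1}\lambda+\frac{S_2+o(1)}{\lambda^2},
\]
with $S_1=2i\bar u$ and $S_2=4|u|^2-(v-E)$. Thus $v-E=|S_1|^2-S_2$. By Green's formula, for $k=1,2$,
\[
S_k=\frac1{2\pi i}\oint_{|\lambda|=R}\lambda^{k-1}S\,d\lambda+\frac1\pi\int_{|\lambda|>R}\lambda^{k-1}\partial_{\bar\lambda}S\,d^2\lambda,
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{perdet}]
Call the determinant $d(t)$. It vanishes exactly when $\ker L_\zeta\neq0$, and it suffices to show that $d'=0$ wherever $d\neq0$. Let all operators act on functions of the form $e^{i\zeta\cdot x}f$ with $f$ periodic. Put $\cR=(L-E)^{-1}$ and $\cR_0=(-\Delta-E+c)^{-1}$. Let $J_\varepsilon$ be the convolution with $j_\varepsilon=\varepsilon^{-2}j(\cdot/\varepsilon)$, where $j\in C_0^\infty(\R^2\setminus0)$ and $\int j=1$.

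The operator $\cR-\cR_0$ is of trace class. The functions $\partial_tv$ and $B$ have zero mean, so $\Tr(J_\varepsilon\cR_0\partial_tv)=\Tr(J_\varepsilon B)=0$. Using (\ref{triple}) and cyclicity of the trace, we get
\[
\frac{d'}d=\Tr\big((\cR-\cR_0)\partial_tv\big)=\lim_{\varepsilon\to0}\Tr(J_\varepsilon\cR\,\partial_tv)=\lim_{\varepsilon\to0}\Tr\big([v,J_\varepsilon]\,\cR\,(A+B)\big).
\]
The transpose of $A+B$ is $-A$. So if $G(x,y)$ is the kernel of $\cR$, the last trace equals
\begin{equation}\label{anomaly}
-\int j_\varepsilon(h)\int_{\mathbb T}\big(v(x+h)-v(x)\big)(A_yG)(x,x+h)\,dx\,dh.
\end{equation}
By Hadamard's expansion, $G(x,x+h)$ differs near $h=0$ by a $C^3$ function from $-\frac1{4\pi}\mathcal U\ln|h|^2$, where $\mathcal U=1+\frac14(v(x)-E)|h|^2+O(|h|^3)$ is smooth. Regarding $h$ as a complex number, we find
\[
(A_yG)(x,x+h)=-\frac1\pi\Re\Big(\frac8{h^3}-(v(x)-E)\frac{\bar h}{h^2}+\frac{w(x)}h\Big)+O\big(|\ln|h||\big).
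\]
The term with $h^{-3}$ contributes zero to the inner integral in (\ref{anomaly}). In the other terms write $v(x+h)-v(x)=h\cdot\nabla v+O(|h|^2)$. We have $\int(v-E)\nabla v=0$, and $\int w\nabla v=0$ because the symbol $\bar\eta/\eta$ is even. So (\ref{anomaly}) is $O(\varepsilon|\ln\varepsilon|)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{perhigh}]
Let $\rho=2^kR$ with $k\geqslant0$, $\rho\leqslant|\xi|<2\rho$, and $Z=Z_\rho(v)\leqslant\delta_1$. Write $P=P^{-\xi/2+ip}$, where $|p-p_\xi|\leqslant1/12$. For $\eta\in\Gamma^*\setminus\{0,\xi\}$ put $g(\eta)=(|\eta||\eta-\xi|)^{-1}$ and $G=1/P$; set $g=G=0$ at $0$ and $\xi$. As in (\ref{P}), $|P|\geqslant|\eta||\eta-\xi|$ when $p=p_\xi$. If $R_1\geqslant2+2m$ and $\eta\ne0,\xi$, then also $|\nabla_pP|\leqslant2|p|+2|\eta-\xi/2|\leqslant6|\eta||\eta-\xi|$. Hence $|G|+|\nabla_pG|\leqslant Cg$.

\emph{Estimates.} Split a sequence as $f=f_-+f_+$ according to whether $|\eta|\leqslant4\rho$ or not. Using Lorentz norms, put
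\[
\|f\|_\cX=\rho^{1/2}\|f_-\|_{\ell^{4/3,2}}+\big\||\eta|f_+\big\|_{\ell^2},\qquad\|f\|_{\cX'}=\rho^{-1/2}\|f_-\|_{\ell^{4,2}}+\big\||\eta|^{-1}f_+\big\|_{\ell^2}.
\]
These norms are dual up to constants. We claim that
\begin{equation}\label{three}
\|gf\|_\cX\leqslant C\|f\|_{\cX'},\qquad\big\||\hat v|*f\big\|_{\cX'}\leqslant CZ\|f\|_\cX,\qquad\sum_{\rho\leqslant|\xi|<2\rho}\|g\hat v\|_\cX^4\leqslant C\rho^2Z^4.
\end{equation}
The first bound holds because $g\leqslant\rho^{-1}(|\eta|^{-1}+|\eta-\xi|^{-1})$, so that $\|g\|_{\ell^{2,\infty}}\leqslant C/\rho$, while $g\leqslant2|\eta|^{-2}$ for $|\eta|>4\rho$.

For the second bound we estimate $\sum|\hat v(\eta-\eta')f(\eta)f'(\eta')|$ in three parts. For $f_-,f'_-$ use $\|\hat v\|_{\ell^2(|\eta|\leqslant8\rho)}\leqslant C\rho Z$ and O'Neil's inequality $\ell^{4/3,2}*\ell^{4/3,2}\subset\ell^2$ \cite{O}. For $f_-,f'_+$ use $\|f_-\|_{\ell^1}\leqslant C\|f\|_\cX$ and $\sum_{|\eta'|>4\rho}|\hat v(\eta-\eta')|^2|\eta'|^{-2}\leqslant CZ^2$, valid for $|\eta|\leqslant4\rho$. For $f_+,f'_+$ use $\sum_{|\eta|,|\eta'|>4\rho}|\hat v(\eta-\eta')|^2|\eta|^{-2}|\eta'|^{-2}\leqslant CZ^2$.

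The third bound is modeled on the $L^4$ estimates of \cite{NRT}. H\"older's inequality gives $\|\hat v_-/|\eta|\|_{\ell^{4/3}}\leqslant C\rho^{1/2}Z$. Therefore
\[
\|g\hat v\|_\cX\leqslant CZ+C\rho^{-1/2}\Big(\sum_{\eta\ne\xi}|\hat v_-(\eta)|^{4/3}|\xi-\eta|^{-4/3}\Big)^{3/4}.
\]
By the Hardy--Littlewood--Sobolev inequality, the last factor has $\ell^4$ norm in $\xi$ at most $C\|\hat v_-\|_{\ell^2}\leqslant C\rho Z$. This proves (\ref{three}). After the substitution $\eta\mapsto\xi-\eta$, the same argument bounds $g\,\hat v(\xi-\cdot)$.

\emph{Reduction to a matrix.} Let $V$ be the convolution with $\hat v$. For small $\delta_1$, (\ref{three}) allows us to solve the equation $L_{-\xi/2+ip}f=0$ in $\cX$ for all Fourier coefficients other than those at $0$ and $\xi$. So the kernel is nontrivial exactly when the compression of $P+\sum_{n\geqslant1}V(-GV)^{n-1}$ to these two modes is singular. The operators commute with $f(\eta)\mapsto\overline{f(\xi-\eta)}$, so this compression has the form
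\[
\begin{pmatrix}\mathsf a(p)&\overline{\mathsf b(p)}\\ \mathsf b(p)&\overline{\mathsf a(p)}\end{pmatrix},\qquad\text{and}\qquad O_\xi=\{|\mathsf a|=|\mathsf b|\}.
\]
The unit vectors at $0$ and $\xi$ have $\cX$ norm $O(\rho^{1/2})$. Thus $\mathsf a-P(0)$ and $\mathsf b$ are $O(\rho Z)$ in $C^1$ with respect to $p$. With $p'=p-p_\xi$ we have $P(0)=-2p_\xi\cdot p'-i\xi\cdot p'-|p'|^2$. So for small $\delta_1$ and large $R_1$ the function $\mathsf a$ has a zero $p_*=p_\xi+O(Z)$, and with $b_\xi:=\mathsf b(p_*)$,
\[
\tfrac12|\xi||p-p_*|\leqslant|\mathsf a(p)|\leqslant3|\xi||p-p_*|,\qquad|\mathsf b(p)-b_\xi|\leqslant\tfrac14|\xi||p-p_*|.
\]
Hence $\frac14|b_\xi|\leqslant|\xi||p-p_*|\leqslant4|b_\xi|$ on $O_\xi$. Every ray from $p_*$ meets $O_\xi$, since $|\mathsf a|>|\mathsf b|$ on the boundary of the disk. This gives the first assertion.

\emph{Comparison with $\hat v$.} We have $b_\xi-\hat v(\xi)=\sum_{n\geqslant2}b_{\xi,n}$, where $b_{\xi,n}$ is the term with $n$ factors $V$. The $n$ frequencies of $v$ in $b_{\xi,n}$ add up to $\xi$, so one of them has length at least $\rho/n$. Let $v_{\rho,n}$ be the part of $v$ with such frequencies. For $n\geqslant3$ apply the third bound in (\ref{three}) to the two outer factors, and the first two bounds to the others. This gives
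\begin{equation}\label{bn}
\Big(\sum_{\rho\leqslant|\xi|<2\rho}|b_{\xi,n}|^2\Big)^{1/2}\leqslant nC^n\rho\,Z^{n-1}Z_\rho(v_{\rho,n}).
\end{equation}
For $n=2$ we have $|b_{\xi,2}|\leqslant C\,u*(u1_{|\eta|\geqslant\rho/2})$ with $u=|\hat v|/|\eta|$. Here (\ref{bn}) follows from $\|u\|_{\ell^1(|\eta|\leqslant\rho)}\leqslant C\rho Z$ and $\|u\|_{\ell^2(|\eta|>\rho)}\leqslant CZ$. Finally, $\sum_\rho\rho^{2s+2}Z_\rho(v_{\rho,n})^2\leqslant C_sn^{2s+2}\|v\|_{H^s}^2$, and summation over $n$ gives the second assertion.
\end{proof}

In the next two proofs we use Carleman's inequality \cite[Section XI.6]{DS}:
\begin{equation}\label{carleman}
|\detm(I+K)|\;\|(I+K)^{-1}\|\leqslant\exp\tfrac12\big(1+\|K\|_{\fS_2}^2\big).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lowlemma}]
Let $\lambda\in T$. One of $|P_\lambda(\eta')|$, $|P_\lambda(\eta'+\eta)|$ is at least $|\eta|^2/4$. So by (\ref{P})
\[
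\int\frac{d\eta'}{|P_\lambda(\eta')P_\lambda(\eta'+\eta)|}\leqslant2\int\frac{d\eta'}{|P_\lambda|\max(|P_\lambda|,|\eta|^2/4)}\leqslant\frac{C\ln(2+|\eta|)}{|\eta|\jb\eta},
\]
and $\|K_\lambda(f)\|_{\fS_2}\leqslant C\|f\|_X$. As $p>4$, the integrals $\int_{|\eta|<1}|\eta|^{1/q-2}|\hat v_0^j|^2$ are bounded for some $q\in(1,2)$. In particular $\|v_0^j\|_X$ is bounded.

Let $Y(\lambda)=\hat v(0)-a(\lambda)$ for the solution $v=v^j$. This quantity does not depend on $t$. By (\ref{bform}) with $\xi=0$ and (\ref{carleman}), $|Y(\lambda)|\leqslant C\int|\hat v_0^j|^2/|P_\lambda|$. On $T$ we have $P_\lambda=|\eta|^2+2i\Im(\lambda\eta)$, so the $L^q(T)$ norm of $1/P_\lambda(\eta)$ is at most $C\min(|\eta|^{1/q-2},|\eta|^{-2})$. Hence $\|Y\|_{L^q(T)}\leqslant C$ uniformly in $j$. Together with (\ref{traceform}) and (\ref{tails}) this proves the second assertion.

For the first assertion we use a substitution of Miura type; compare \cite{NPT} at zero energy. At any time put $\phi=\ln\mu(\cdot,\lambda)$, $\lambda\in T$. The positive function $\mu$ tends to $1$ at infinity, and by (\ref{P}) and (\ref{H}), $\mu-1\in L^4$ and $\nabla\mu\in L^2$. So $\nabla\phi$ and $\mu-1-\phi$ belong to $L^2$. The equation for $\mu$ gives
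\[
v=|\nabla\phi|^2-P_\lambda(-i\nabla)\phi,\qquad v-v\mu-|\nabla\phi|^2=P_\lambda(-i\nabla)(\mu-1-\phi).
\]
The second identity and (\ref{vanish}) show that $Y(\lambda)=\|\nabla\phi\|_{L^2}^2$. The first then gives
\[
|\hat v(\eta)|\leqslant Y(\lambda)+|\eta|^{-1}|P_\lambda(\eta)|\,|\widehat{\nabla\phi}(\eta)|.
\]
For $|\eta|=\tau<1$ average this over the arc $I_\eta\subset T$ of length $\tau$ centered at $\bar\eta/|\eta|$, on which $|P_\lambda(\eta)|\leqslant2\tau^2$. We obtain
\[
|\hat v(\eta)|^2\leqslant2\Big(\frac1\tau\int_{I_\eta}Y\,|d\lambda|\Big)^2+8\tau\int_T|\widehat{\nabla\phi}(\eta)|^2|d\lambda|.
\]
By Young's inequality on the circle,
\[
\int_{|\eta|<1}\frac{|\hat v|^2}{|\eta|}\,d\eta\leqslant C\|Y\|_{L^q}^2\int_0^1\tau^{1-2/q}d\tau+C\|Y\|_{L^1}\leqslant C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{conv}]
Let $\xi$ range over a compact set $\cA\subset\C\setminus0$, on which the constants may depend. Put $\varepsilon=\min(1/4,s+1)$ and
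\begin{gather*}
h(\eta)=\min(|\eta|^{-1-\varepsilon},|\eta|^{-2+\varepsilon}),\qquad k(\eta)=\min(|\eta|^{-1},|\eta|^{-2+2\varepsilon}),\qquad h_\xi=h+h(\cdot-\xi),\\
d_\xi(\eta)=\min\big(|\eta|^{\pm1},|\eta-\xi|^{\pm1}\big),\qquad Q_\xi(f)=\int\big(k(\eta)+k(\eta-\xi)\big)|\hat f|^2d\eta.
\end{gather*}
By (\ref{P}) and the inequality $h*h\leqslant Ck$, for a real potential $f$ we have
\begin{equation}\label{Q}
|P_\lambda|^{-1}\leqslant Cd_\xi^\varepsilon h_\xi,\qquad\|K_\lambda\|_{\fS_2}^2+\|h_\xi^{1/2}Vh_\xi^{1/2}\|_{\fS_2}^2+\|y_0\|_{L^2}^2\leqslant CQ_\xi(f).
\end{equation}
As $p>4$, $Q_\xi(v_0)$ is bounded and $Q_\xi(v_0^j-v_0)\to0$ uniformly on $\cA$. By Statement \ref{trace} and (\ref{carleman}), the operators $(I+K_\lambda(v_0^j))^{-1}$ are uniformly bounded. So by (\ref{bform}), $b^j-\hat v_0^j$ converges uniformly on $\cA$, and $b^j$ converges in $L^2(\cA)$. Near the origin $\int_{|\xi|<\delta}|b^j|^2\leqslant C\delta$ by Lemma \ref{lowlemma}, and near infinity we have (\ref{tails}).
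\end{proof}

\begin{proof}[Proof of Lemma \ref{disp}]
1. It suffices to show that $\tilde u_n=u_n(\cdot+x_n)\to0$ in distributions for an arbitrary sequence $x_n$. Let $\mu_n(x,\lambda)$ be the Faddeev function of $u_n$ at the point $x+x_n$. Then
\[
\partial_{\bar\lambda}\mu_n=\varrho_n\bar\mu_n,\qquad\varrho_n=r^{j_n}e^{it_n\omega(\xi)+i(x+x_n)\cdot\xi}.
\]
By Lemma \ref{lowlemma}, $\varrho_n$ is bounded in $\mathcal H=L^2(\Lambda,|\lambda|^{2s+2}d^2\lambda)$. The Hessian determinant of $\omega$ is a nonzero rational function. So by stationary phase and density, $\sup_x|\int e^{it\omega+ix\cdot\xi}F\,d\xi|\to0$ as $|t|\to\infty$ for every $F\in L^1$. With Lemma \ref{conv} this shows that $\varrho_n\to0$ weakly in $\mathcal H$.

By Statement \ref{vekua}, $\mu_n=e^{\varphi_n-\varphi_n(\infty)}$, where $\varphi_n$ is given by (\ref{phi}) with $f_n=\varrho_ne^{-2i\Im\varphi_n}$. Since $s>-1$, the maps $f\mapsto\varphi$ and $f\mapsto\varphi(\infty)$ are bounded from $\mathcal H$ to $H^1(1<|\lambda|<R)$, for every $R$, and to $\C$. So $e^{-2i\Im\varphi_n}$ is precompact in $L^2_{\rm loc}$, and $f_n\to0$ weakly in $\mathcal H$. It follows that $\varphi_n-\varphi_n(\infty)\to0$ weakly in $H^1(2<|\lambda|<3)$, with a bound independent of $x$. By Trudinger's inequality $\mu_n(x,\cdot)\to1$ in $L^2(2<|\lambda|<3)$, again with a bound independent of $x$. Given a disk $\mathcal D$, dominated convergence now provides points $\lambda_n$ of this annulus for which $\mu_n:=\mu_n(\cdot,\lambda_n)\to1$ in $L^2(\mathcal D)$.

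Choose $\sigma\in(1/2,1)$ with $2\sigma-1\geqslant-s$. By the Sobolev product estimate, $|\int\tilde u_n|f|^2|\leqslant C\|f\|_{H^\sigma}^2$. Let $\chi\in C_0^\infty(\mathcal D)$ be real. Multiplying $P_{\lambda_n}(-i\nabla)\mu_n+\tilde u_n\mu_n=0$ by $\chi^2\bar\mu_n$ and integrating, we get
\[
\|\chi\mu_n\|_{H^1}^2\leqslant C\big(1+\|\chi\mu_n\|_{H^1}+\|\chi\mu_n\|_{H^\sigma}^2\big).
\]
By interpolation $\chi\mu_n$ is bounded in $H^1$, and $\chi(\mu_n-1)\to0$ in $H^\sigma\subset H^{-s}$. Thus
\[
\int\chi\tilde u_n=-\int\chi\big(\tilde u_n+P_{\lambda_n}(-i\nabla)\big)(\mu_n-1)\to0.
\]

2. We keep the notation of the previous proof, with the potential $u_n$. By Lemma \ref{lowlemma}, $\int_\cA Q_\xi(u_n)d\xi\leqslant C\|u_n\|_X^2\leqslant C$. Split both factors $|P_\lambda|^{-1/2}$ in $K_\lambda$ according to whether $d_\xi<\delta$ or not. By (\ref{Q}),
\[
\|K_\lambda(u_n)\|\leqslant C\delta^{\varepsilon/2}Q_\xi(u_n)^{1/2}+\delta^{-2}\|\chi*u_n\|_{L^\infty},
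\]
where $\chi$ is a Schwartz function with $\hat\chi=1$ for $|\eta|\leqslant2/\delta$. So by item 1, $\|K_\lambda(u_n)\|\to0$ in $L^2(\cA)$. The scattering function of $u_n$ is $e^{it_n\omega}b^{j_n}$. By (\ref{bform}) and (\ref{Q}), it differs from $\hat u_n-(2\pi)^{-2}B_n$ by a quantity tending to $0$ in measure on $\cA$, where
\[
B_n(\xi)=\int\frac{\hat u_n(\eta)\hat u_n(\xi-\eta)}{P_\lambda(\eta)}\,d\eta.
\]

It remains to show that $B_n\to0$ in $L^1(\cA)$. Take $\theta\in C_0^\infty(0<|\eta|<2/\delta)$ with $0\leqslant\theta\leqslant1$ and $\theta=1$ on the set $\{\delta\leqslant|\eta|\leqslant1/\delta\}$, which contains $\cA$ for small $\delta$. Insert the factor $\theta(\eta)\theta(\xi-\eta)\theta(\xi)$ into the integral. By (\ref{Q}) and the Cauchy--Schwarz inequality, the error in $L^1(\cA)$ is at most
\[
C\delta^\varepsilon\int_\cA\int h(\eta)|\hat u_n(\eta)\hat u_n(\xi-\eta)|\,d\eta\,d\xi\leqslant C\delta^\varepsilon\|u_n\|_X^2.
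\]
The new bilinear symbol belongs to $C_0^\infty(\R^4)$. Writing it as a Fourier integral, we see that the new integral is the Fourier transform of an absolutely convergent superposition of products of two translates of $\chi*u_n$. Its $L^2$ norm is therefore at most $C_\delta\|\chi*u_n\|_{L^2}\|\chi*u_n\|_{L^\infty}$, which tends to $0$.
\end{proof}

\appendix
\section{Appendix}
\subsection{Local theory}\label{local}
The equation can be written as $\partial_tv=(A_0-E\Omega)v+A_1v+v\,\Omega v$. The operator $A_0-E\Omega$ is skew-adjoint, and $A_1$ is a real vector field. The operator $\Omega$ is skew-adjoint with a Lipschitz symbol. Hence, for real $f,g$ and $s>2$,
\[
\Big|\int fg\,\Omega g\Big|=\frac12\Big|\int g\,[f,\Omega]g\Big|\leqslant C\|f\|_{H^s}\|g\|_{L^2}^2,
\]
so that $v\,\Omega v$ behaves as a transport term. On the plane and on the torus, the usual commutator estimates thus give $\frac d{dt}\|v\|_{H^\sigma}\leqslant C\|v\|_{H^s}\|v\|_{H^\sigma}$ for $\sigma\geqslant s>2$. For two solutions at energies $E$ and $\tilde E$ they give
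\begin{equation}\label{diff}
\frac d{dt}\|v-\tilde v\|_{L^2}\leqslant C\big(\|v\|_{H^s}+\|\tilde v\|_{H^s}\big)\|v-\tilde v\|_{L^2}+C|E-\tilde E|\,\|\tilde v\|_{H^1}.
\end{equation}
By the standard argument of \cite{BS}, problem (\ref{NV}) is locally well posed in $H^s$ for $s>2$. The solution continues, and keeps any additional smoothness, as long as its $H^s$ norm is bounded. Negative times are covered by the symmetry $(x,t)\mapsto(-x,-t)$. If $v_0\in\cZ$, then $\widehat{vw}$ is continuous in $t$ with values in every $\mathcal C_N$. By Duhamel's formula $v(t)\in\cZ$, and $\hat v$ is a $C^1$ function of $t$ with values in every $\mathcal C_N$.

For lower regularity on the plane we use \cite[Theorem 1.1]{CCR}, which says the following. Let $s>-1$ and $v_0\in H^s$. There are a time $t_0>0$, depending only on $\|v_0\|_{H^s}$, $s$ and $|E|$, and a function $v\in C([0,t_0];H^s)$ with this property: whenever $v_0^j\in H^\infty$ and $v_0^j\to v_0$ in $H^s$, the corresponding smooth solutions converge to $v$ in $C([0,t_0];H^s)$. This $v$ is called the solution, and it depends continuously on $v_0$. For $s>1/2$ and $E\leqslant0$ the results of \cite{An,KM} suffice instead.

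By iteration we obtain the fact used in Section \ref{secglobal}. If the smooth solutions $v^j$ are global and bounded in $H^s$, uniformly in $j$, on each bounded time interval, then $v$ is global and $v^j(t)\to v(t)$ in $H^s$ for all $t$.

\subsection{Proof of Statement \ref{classic}}\label{appclassic}
By (\ref{P}), $\|1/P_\lambda\|_{L^q}^q\leqslant C\ell^{2-2q}$ for $1<q<3/2$. Hence $1/P_\lambda$ is a continuous function of $\lambda\in\Lambda$ with values in $L^{4/3}$, and it tends to $0$ at infinity. By the inequalities of Young and H\"older,
\begin{equation}\label{opbounds}
\|K_\lambda\|_{\fS_2}\leqslant C\|\hat v\|_{L^4}\|1/P_\lambda\|_{L^{4/3}},\qquad\|VP_\lambda^{-1}\|_{\mathcal C_N\to\mathcal C_N}\leqslant C\|\hat v\|_{\mathcal C_{N+1}}\|1/P_\lambda\|_{L^{4/3}}.
\end{equation}
In the same way both operators depend continuously on $\lambda$ and $\hat v$. The second one is compact, since it maps bounded sets to bounded equicontinuous subsets of $\mathcal C_{N+2}$. A solution of the homogeneous equation (\ref{H}) gives an element of $\ker(I+K_\lambda)$. This proves the assertions on solvability, continuity and limits.

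By continuity in $\hat v$, it suffices to prove the remaining assertions for $v\in C_0^\infty$. Let $g_\lambda$ be the inverse Fourier transform of $1/P_\lambda$, so that $\mu=1-g_\lambda*(v\mu)$. Let $\mathcal G_\lambda f=g_\lambda*(vf)$, acting in $L^2$ of a disk that contains the support of $v$. Then $D=\detm(I+\mathcal G_\lambda)$, since $\Tr\mathcal G_\lambda^n=\Tr K_\lambda^n$ for $n\geqslant2$.

By (\ref{P}), $e^{ix\cdot\xi}\bar g_\lambda=g_\lambda$. Thus the function $e_\lambda g_\lambda$ is real, and so are $D$ and, on $T$, the function $\mu$. On $T$ the function $e_\lambda g_\lambda$ is the kernel $G_0$ of $(m^2-\Delta)^{-1}$. Indeed, $g_\lambda-G_0/e_\lambda$ lies in $L^5$ and is annihilated by $P_\lambda(-i\nabla)$. So its Fourier transform is supported at the origin, and it vanishes. This gives $D=\detm(I+K^0)$ on $T$.

For $|\lambda|>m$ we have $\partial_{\bar\lambda}(1/P_\lambda)=\pi\overline{\partial_\lambda P_\lambda}\,\delta(P_\lambda)$. The derivative $\partial_\lambda P_\lambda$ vanishes at $\eta=0$ and equals $-|\xi|\ell/\lambda$ at $\eta=\xi$, where the Jacobian of $P_\lambda$ has modulus $|\xi|\ell$. Hence
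\[
\partial_{\bar\lambda}g_\lambda=-\frac{e^{ix\cdot\xi}}{4\pi\bar\lambda}.
\]
As $e_\lambda g_\lambda$ is real, this also shows that $\mathcal G_\lambda$ is smooth in $\lambda$. The symmetry of $g_\lambda$ gives $(I+\mathcal G_\lambda)^{-1}e^{ix\cdot\xi}=e^{ix\cdot\xi}\bar\mu$. Differentiating the equation for $\mu$, we now get the first formula of (\ref{dbar}). Integrating it against $v$ gives the second. Finally,
\[
\partial_{\bar\lambda}\ln|D|=\Tr\big[((I+\mathcal G_\lambda)^{-1}-I)\partial_{\bar\lambda}\mathcal G_\lambda\big]=-\frac1{4\pi\bar\lambda}\int v(\bar\mu-1)\,dx,
\]
and the third formula is the complex conjugate of this one.

\subsection{Proof of Statement \ref{vekua}}\label{appvekua}
The function $f$ is bounded and decays rapidly. So $\Phi$ is bounded and continuous, belongs to $W^{1,q}_{\rm loc}$ for all $q<\infty$, and is holomorphic for $|\lambda|<m$. Hence $\partial_{\bar\lambda}\varphi=f$ for $|\lambda|>m$, and $\varphi$ is real on $T$. By Weyl's lemma $e^{-\varphi}F$ is holomorphic for $|\lambda|>m$. It is real on $T$ and $O(|\lambda|^n)$ at infinity, so by the reflection principle it is a Laurent polynomial of the stated form. For $F=\mu$ it is a real constant, equal to $e^{-\varphi(\infty)}$. In particular $\mu$ never vanishes. On $T$ it is real and tends to $1$ as $x\to\infty$, so it is positive.

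\end{document}
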